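# Lusztig's $p$-adic Deligne–Lusztig conjecture for all unramified elliptic tori, and principal series types in every residual characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\mathbb F_q$ of characteristic $p$. Let $\breve K$ be its completed maximal unramified extension, with residue field $k$ and Frobenius $F$. Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ with $\ell\ne p$.

Let $G$ be a connected reductive $K$-group and $T$ an elliptic maximal torus that splits over a finite unramified extension $E$. For a Borel subgroup $TU$ over $\breve K$, put
$$X=\{g\in G(\breve K): g^{-1}F(g)\in U\cdot FU\}/U .$$
The group $G(K)\times T(K)$ acts on $X$. In 1979 Lusztig [Lu] conjectured that $X$ is an infinite-dimensional variety with $\ell$-adic homology groups. He also predicted that, for $\theta$ in general position, their $\theta$-part lies in one degree and is an irreducible supercuspidal representation.

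### Previous results

**The space $X$.** Division algebras were treated in [Lu, Bo, C1, C2], and Coxeter tori in inner forms of $\mathrm{GL}_n$ in [CI1, CI2]. For Coxeter pairs $(T,U)$, Ivanov and Nie proved that $X$ is a disjoint union of translates of a scheme attached to a parahoric subgroup ([I2, N1]; see [IN1, §4]). For other tori, ind-representability results are known [I1]. To my knowledge, no such decomposition is known for them and the homology has not been computed.

**The parahoric scheme.** Suppose $\theta$ has a Howe factorization, which can fail for small $p$. Then the scalar product formula is due to Chan [C3], the decomposition to Nie [N2], and concentration in one degree to Ivanov–Nie [IN2]. For all $p$, Liu–Nie–Yu [LNY1, LNY2] computed the self-intertwining of the *alternating sum* of the cohomology and obtained supercuspidal representations from it.

**Types.** Roche [Ro] constructed types for the principal series of split groups and computed their Hecke algebras. He excludes small primes, for example $p=2$ in types $B,C,D$ and $p\le7$ in types $E_7,E_8$. Solleveld [So] describes these blocks without using types.

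### New results

Let $\Phi$ be the root system of $T$ and $W$ its Weyl group. For a smooth character $\theta$ of $T(K)$, put $\chi=\theta\circ N_{E/K}$ on $T(\mathcal O_E)$ and $\chi_\alpha=\chi\circ\alpha^\vee$. Let $d_\alpha\geq0$ be minimal with $\chi_\alpha(1+\mathfrak p^{d_\alpha+1})=1$. Call $\theta$ *nonsingular* if $\chi_\alpha\neq1$ for all $\alpha$.

Let $o$ be the $F$-fixed point of the reduced apartment of $T$. Put $\epsilon_\alpha=1$ if $\alpha$ is a root of the reductive quotient at $o$, and $\epsilon_\alpha=0$ otherwise.

**Theorem A.** *Let $K,G,T$ be arbitrary as above.*

1. *$T$ lies in an admissible Borel subgroup (§4). For such a Borel subgroup, $X$ is an ind-scheme with homology groups $H_i(X)$ (Definition 4.4).*
2. *If $\theta$ is nonsingular, then $H_i(X)[\theta]\ne0$ exactly for*
$$i=r_\theta:=\sum_{\alpha\in\Phi^+\cap F\Phi^-}(d_\alpha+\epsilon_\alpha).$$
3. *The representation $\pi(T,\theta)=H_{r_\theta}(X)[\theta]$ is then a finite direct sum of irreducible supercuspidal representations. For any two nonsingular pairs,*
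$$\dim\mathrm{Hom}_{G(K)}(\pi(T',\theta'),\pi(T,\theta))=\#\,T(K)\backslash\{g\in G(K):{}^g(T',\theta')=(T,\theta)\}.$$
4. *If $\theta$ has trivial stabilizer in $W^F$, then $\theta$ is nonsingular and $\pi(T,\theta)$ is irreducible.*

By (3), $\pi(T,\theta)$ is independent of all choices and determines $(T,\theta)$ up to conjugacy. For a division algebra of invariant $1/n$ and $\theta$ primitive of level $h$, we get $r_\theta=(n-1)(h-1)$, as in [C1].

Lusztig left the definition of homology open. Ours extends the one used for Coxeter tori. We make no claim about singular $\theta$ or about arbitrary Borel subgroups.

The proof uses the following theorem, which removes Roche's restrictions.

**Theorem B.** *Let $G$ be split over any non-archimedean local field $E$, with split maximal torus $T$. Let $\chi$ be any smooth character of $T(\mathcal O_E)$, and let $N_\chi$ be its stabilizer in $N_G(T)(E)$. For generic $x$, let $J_x$ be the group of §2.*

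1. *$(J_x,\chi)$ is a $G$-cover of $(T(\mathcal O_E),\chi)$, hence a type for the corresponding Bernstein block.*
2. *Its intertwining set is $J_xN_\chi J_x$.*
3. *Its Hecke algebra is $H(W^0,q_E)\rtimes C$. Here $W^0$ is the affine Weyl group of $\{\alpha:\chi_\alpha=1\}$, and $N_\chi/T(\mathcal O_E)=W^0\rtimes C$ with $C$ the stabilizer of an alcove.*

### Method

The key idea comes from Chan [C1, Proposition 3.4], building on [Bo]. One views the $\theta$-part as the cohomology of a rank one local system and removes two paired root coordinates at a time. Where one coordinate is nonzero, the sheaf is nontrivial along the other, so that locus contributes nothing.

We use this step to move through the apartment. The paired coordinates are the two sides of a wall, and crossing the walls along a ray contracts $X$ cohomologically onto translates of one finite-dimensional variety. We also borrow the reduction method of [DL], the approximation by affine Deligne–Lusztig varieties of [CI1], the eigenspace chambers of [HN], and the idempotent calculus of [HL].

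## 2. Groups attached to a character

Let $G$ and $T$ be split over $E$, and fix a Chevalley system $(u_\alpha)$. Points are taken in $E$, in a finite unramified extension, or in $\breve E$. Write $v$ for the valuation, $[a]$ for a Teichmüller lift, $T_0=T(\mathcal O)$, and $T_m$ for the congruence subgroups of $T_0$. We use the identities
$$[u_\alpha(a),u_\beta(b)]=\prod_{i,j\ge1} u_{i\alpha+j\beta}(C_{ij}a^ib^j)\qquad(\beta\ne\pm\alpha),\tag{1}$$
$$u_\alpha(a)u_{-\alpha}(b)=u_{-\alpha}\big(\tfrac b{1+ab}\big)\,\alpha^\vee(1+ab)\,u_\alpha\big(\tfrac a{1+ab}\big),\tag{2}$$
$$w_\alpha(a):=u_\alpha(a)u_{-\alpha}(-\tfrac1a)u_\alpha(a)=u_{-\alpha}(-\tfrac1a)u_\alpha(a)u_{-\alpha}(-\tfrac1a)=\alpha^\vee(a)w_\alpha(1).\tag{3}$$

A *pattern* is a function $f:\Phi\to\mathbb Z$ satisfying $f(\alpha)+f(-\alpha)\ge1$ and $f(i\alpha+j\beta)\le if(\alpha)+jf(\beta)+v(C_{ij})$.

**Lemma 2.1** (cf. [BT, §6.4]). *Let $f$ be a pattern, and let $S\subset T_0$ be a subgroup containing all $\alpha^\vee(1+\mathfrak p^{f(\alpha)+f(-\alpha)})$. Then*
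$$\prod_{\alpha<0}u_\alpha(\mathfrak p^{f(\alpha)})\cdot S\cdot\prod_{\alpha>0}u_\alpha(\mathfrak p^{f(\alpha)})$$
*is a group, with unique factorization. It does not depend on the positive system or on the order within either product.*

*Proof.* By (1), each product is a group and is independent of the order. Let $\alpha$ be simple. The product over the other positive roots is normalized by both groups $u_{\pm\alpha}(\mathfrak p^{f(\pm\alpha)})$, and likewise on the negative side. By (2), the set is therefore unchanged when $\alpha$ and $-\alpha$ are exchanged. So it is independent of the positive system, and hence stable under left multiplication by every factor. Uniqueness holds in the big cell. ∎

When $S=T_0$ we call this a *pattern group*. Intersecting two pattern groups corresponds to taking the maximum of the patterns.

Fix a smooth character $\chi$ of $T(\mathcal O_E)$. Over a finite unramified extension, $\chi$ denotes its composite with the norm. This changes neither $d_\alpha$ nor whether $\chi_\alpha=1$. For $x$ in the reduced apartment $\mathcal A$, the *$x$-level* of $u_\alpha(a)$ is
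$$v(a)+\alpha(x)-d_\alpha/2.$$

**Lemma 2.2** (cf. [LNY1, §3]). *For $\gamma=i\alpha+j\beta$ in (1), we have $d_\gamma\le\max(d_\alpha,d_\beta)+2v(C_{ij})$.*

*Hence, if $u_\alpha(a)$ and $u_\beta(b)$ have levels $l$ and $l'$, the $\gamma$-factor has level at least $il+jl'$. The inequality is strict if $d_\alpha,d_\beta>0$, and also if $d_\gamma=0<\max(d_\alpha,d_\beta)$.*

*Proof.* Put $d=\max(d_\alpha,d_\beta)$. If $\gamma^\vee\in\mathbb Z\alpha^\vee+\mathbb Z\beta^\vee$, then $d_\gamma\le d$. Otherwise the rank two root systems show that $\alpha,\beta$ are short and $\gamma$ is long. In that case $m\gamma^\vee=i\alpha^\vee+j\beta^\vee$ and $C_{ij}=\pm m$, with $m\in\{2,3\}$.

We may assume $e=v(m)<\infty$. The character $\chi_\gamma^m$ is trivial on $1+\mathfrak p^{d+1}$, and $(1+\mathfrak p^r)^m=1+\mathfrak p^{r+e}$ for $r>e$. So $d_\gamma\le\max(d,e)+e\le d+2e$.

The remaining claims follow because the excess in level is $v(C_{ij})+(id_\alpha+jd_\beta-d_\gamma)/2$. ∎

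Thus $T_0$ and the root elements of positive $x$-level generate a pattern group $J_x$, whose pattern satisfies $f(\alpha)+f(-\alpha)>d_\alpha$. Let $J_x^+$ be the version with $S=T_1$.

Over a finite extension of $E$, Lemma 2.1 with $S=\ker\chi$ shows that $\chi$ extends to a character of $J_x$ that is trivial on the root elements. Let $J_x^\flat$ be the version with $S=T_1\cap\ker\chi$. For $x$ near the origin in the positive chamber, $J_x$ is Roche's group.

**Lemma 2.3.** *Root elements of $z$-level $\geq0$ normalize $J_z^+$ and $J_z^\flat$. Modulo $J_z^\flat$, the group $T_1$ and the root elements of level $0$ with $d_\alpha>0$ all commute, except that $[u_\alpha(a),u_{-\alpha}(b)]\equiv\alpha^\vee(1+ab)$.*

*Proof.* Commuting a root element with $T_1$ raises its level. For non-proportional roots, use Lemma 2.2. For opposite roots, use (2), noting that $v(ab)$ equals $d_\alpha$ plus the sum of the two levels. ∎

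For an *affine root* $\psi=(\alpha,n)$, with gradient $\alpha$, put
$$U_\psi=u_\alpha(\mathfrak p^n),\qquad u_\psi(a)=u_\alpha([a]\varpi^n),\qquad \psi(x)=\alpha(x)+n-d_\alpha/2 .$$
Its partner $\psi^*=(-\alpha,d_\alpha-n)$ satisfies $\psi^*(x)=-\psi(x)$.

The hyperplanes $\psi=0$ are the *walls*. A wall is *singular* if $\chi_\alpha=1$, and a point is *generic* if it lies on no wall. Let $\delta(x,y)$ be the number of walls separating generic points $x$ and $y$. Write $\delta=\delta_0+\delta_1$, where $\delta_0$ counts the singular walls.

## 3. Proof of Theorem B

Let $Q=q_E$ and $\mathcal H=C_c^\infty(G(E))$. Let $e_x\in\mathcal H$ be the idempotent of $(J_x,\chi)$. For $w\in N_\chi$ we have $we_xw^{-1}=e_{wx}$.

**Lemma 3.1.** *Let $x,y,z$ be generic.*

*(a) If no wall separates $y$ from both $x$ and $z$, then $e_xe_ye_z=e_xe_z$.*

*(b) Suppose exactly one wall $\psi=0$ separates $x$ and $y$, with $\psi=(\alpha,n)$ and $\psi(y)>0$. If it is nonsingular, then $e_xe_ye_x=Q^{-1}e_x$. If it is singular, put $s=w_\alpha(\varpi^n)$ and $\tau=Qe_xse_x$. Then*
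$$\tau^2=Q^2e_xe_ye_x=(Q-1)\tau+Qe_x.$$

*(c) The map $e_y:e_xV\to e_yV$ is bijective for every smooth representation $V$.*

*(d) Put $I_{x,y}=Q^{\delta_1(x,y)/2}e_xe_y$. If no singular wall separates $y$ from both $x$ and $z$, then $I_{x,y}I_{y,z}=I_{x,z}$.*

*Proof.* (a) Choose a positive system on which $\alpha(z)\ge\alpha(x)$. The negative root groups of $J_y$ lie in $J_x$, and the positive ones lie in $J_z$. So $J_y=(J_y\cap J_x)(J_y\cap J_z)$.

(b) We have $e_xe_ye_x=Q^{-1}\sum_a e_xu_\psi(a)e_x$, summed over the residue field. Let $a\neq0$.

If $d_\alpha>0$, then by Lemma 2.3, $u_\psi(a)$ conjugates $u_{\psi^*}(b)\in\ker\chi$ to an element of $J_x$ on which $\chi$ takes the value $\chi_\alpha(1+[ab]\varpi^{d_\alpha})$. This differs from $1$ for some $b$, so the term vanishes.

If $d_\alpha=0$, the term equals $\chi_\alpha([a])e_xse_x$ by (3). Summing over $a$ gives both formulas for $e_xe_ye_x$. In the singular case we also have $s\in N_\chi$, $se_xs^{-1}=e_y$ and $\chi(s^2)=1$, which gives $\tau^2=Q^2e_xe_ye_x$.

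(c) For adjacent $x,y$, both $e_xe_ye_x$ and $e_ye_xe_y$ are invertible by (b). In general, apply (a) along a minimal gallery.

(d) By (a) and induction, we may assume that one wall separates $y$ and $z$. If $x$ lies on the side of $y$, apply (a). Otherwise the wall is nonsingular, and $e_xe_ye_z=e_xe_ze_ye_z=Q^{-1}e_xe_z$. ∎

**Proof of B(1).** Lemma 2.1 gives the required Iwahori decompositions. For $t\in T(E)$, the element $e_xte_x=e_xe_{tx}t$ is supported on $J_xtJ_x$ and is invertible by (c). So $(J_x,\chi)$ is a cover [BK, 8.1], and hence a type [BK, 8.3].

**Proof of B(2).** Let $M_{x,y}$ be the span of the elements $e_xwe_y$ with $w\in N_\chi$. These are nonzero. They are linearly independent for $w\in T_0\backslash N_\chi$, because $J_x$ and $J_y$ lie in Iwahori subgroups containing $T_0$. We prove
$$e_x\mathcal He_y=M_{x,y}.\tag{4}$$

*Step 1: $e_zM_{x,y}=M_{z,y}$, and similarly on the right.* We may assume that $x$ and $z$ are adjacent. If $wy$ lies on the side of $x$, then $e_ze_xwe_y=e_zwe_y$ by (a).

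Otherwise $e_ze_xwe_y=(e_ze_xe_z)we_y$. By (b) and the first case, this equals $Q^{-1}e_zwe_y$, plus $(1-Q^{-1})e_zswe_y$ if the wall is singular. Since $swy$ lies on the side of $x$, the map is triangular and onto.

*Step 2: injectivity.* Fix a Borel subgroup $B=TU$. Let $\mathrm{pr}:\mathcal H\to\overline{\mathcal H}$ be the passage to $(T_0U,\chi)$-coinvariants on both sides.

Let $h\in e_x\mathcal He_x$ and let $y-x$ be dominant. Then $e_yhe_y$ is the two-sided average of $h$ over $U\cap J_y$, so $\mathrm{pr}(e_yhe_y)=\mathrm{pr}(h)$. If $\mathrm{pr}(h)=0$, this average vanishes for sufficiently dominant $y$, and then $h=0$ by (c). Thus $\mathrm{pr}$ is injective on $e_x\mathcal He_x$. By Step 1, $\mathrm{pr}(M_{x,x})=\mathrm{pr}(M_{y,y})$.

*Step 3: $\mathrm{pr}(M_{x,x})=\overline{\mathcal H}$.* Filter $\overline{\mathcal H}$ using open unions of Bruhat cells, adding one cell at a time. Each graded piece is a quotient of the coinvariants of some $C_c^\infty(BwB)$. These coinvariants are spanned by one class for each subset $UT_0wU$, obtained by integration. The class is zero unless $w\in N_\chi$.

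Fix $w\in N_\chi$ and a small principal congruence subgroup $G_m$. Take $y$ so dominant that $J_y\cap U^-\subset G_m$, and put $H=J_y\cap G_m$. Then $\chi|_H=1$ and $J_y=(J_y\cap B)H$. So $\mathrm{pr}(e_ywe_y)$ is a positive multiple of $\mathrm{pr}(1_{HwH})$.

For large $m$, the set $HwH$ lies in the relevant open union of cells, and it meets $BwB$ inside $U(\ker\chi)wU$. Its class in the graded piece is therefore a positive multiple of the generator for $w$. Hence $\mathrm{pr}(M_{x,x})=\overline{\mathcal H}$.

Steps 2 and 3 give (4) for $x=y$. Step 1 and (c) give the general case.

**Proof of B(3).** We first extend $\chi$ to $N_\chi$. The Tits lifts satisfy $\dot u\dot w=\prod\alpha^\vee(-1)\cdot\dot{(uw)}$, where the product runs over $\alpha>0$ with $u^{-1}\alpha<0$ and $(uw)^{-1}\alpha>0$ [LS, Lemma 2.1.A].

Let $l(w)$ count the $\alpha>0$ with $w^{-1}\alpha<0$ and $\chi_\alpha(-1)=-1$. If $u$ and $w$ fix $\chi$, then $\chi$ takes the value $(-1)^{(l(u)+l(w)-l(uw))/2}$ on this product. So
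$$\tilde\chi(\lambda(\varpi)t\dot w)=\chi(t)(\sqrt{-1})^{l(w)}$$
is a character of $N_\chi$.

On the reflections $s$ of Lemma 3.1(b), $\tilde\chi$ takes conjugation-invariant values $\pm1$. Twisting by a sign character of $W^0\rtimes C$, we may assume these values are $1$. Here $C$ stabilizes the alcove of $x$ for the singular walls.

By (4), the elements $T_w=Q^{\delta_0(x,wx)}\tilde\chi(w)^{-1}I_{x,wx}w$ form a basis of $e_x\mathcal He_x$. By (d), $T_wT_{w'}=T_{ww'}$ whenever the Coxeter lengths $\delta_0(x,wx)$ add.

For a simple reflection $s$, choose $y$ in the same singular alcove and adjacent to the wall of $s$. By (d), conjugation by $I_{x,y}$ carries $Qe_yse_y$ to $T_s$. So $T_s^2=(Q-1)T_s+Q$ by (b). These are the defining relations of $H(W^0,Q)\rtimes C$. ∎

## 4. The space $X$ and its homology

We return to Theorem A. Groups now denote their $\breve K$-points. All schemes are perfect schemes over $k$, "smooth" means perfectly smooth, and Tate twists are omitted.

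Frobenius acts on $\mathcal A$ with finite order, and it permutes the affine roots with $(F\psi)(Fx)=\psi(x)$. Its unique fixed point $o$ is the barycenter of the orbit of the origin, so $\alpha(o)\in\mathbb Q$ for all $\alpha$.

Call a regular vector $\xi$ *admissible* if the following two conditions hold:

- $\alpha(\xi)/\beta(\xi)\notin\mathbb Q$ whenever $\beta\ne\pm\alpha$;
- no root satisfies $0<\alpha(\xi)<\min(\alpha(F\xi),\alpha(F^{-1}\xi))$.

A Borel subgroup is *admissible* if its chamber contains such a vector.

**Lemma 4.1.** *Admissible vectors exist.*

*Proof.* Since $T$ is elliptic, $2-F-F^{-1}$ is diagonalizable with positive eigenvalues. Choose a generic vector $\xi_j$ in each eigenspace, and put $\xi=\sum\varepsilon^j\xi_j$ with $\varepsilon>0$ small. Comparing leading terms gives $\alpha(\xi)\,\alpha(2\xi-F\xi-F^{-1}\xi)>0$ for every $\alpha$. This open condition implies the second requirement, and a small perturbation gives the first. ∎

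Fix an admissible $\xi$ and the corresponding $U$. A positive root is a *peak* if $\alpha(\xi)$ exceeds both $\alpha(F^{\pm1}\xi)$. The negative of a peak is a *trough*. The number of signs for which $\alpha(F^{\pm1}\xi)>\alpha(\xi)$ is
$$0\text{ for peaks},\qquad 2\text{ for troughs},\qquad 1\text{ for all other roots}.\tag{5}$$

For a subgroup $J$, put
$$Y(J)=\{g\in G:g^{-1}F(g)\in J\cdot FJ\}/J .$$
Our pattern groups $J$ lie in Iwahori subgroups. So $Y(J)$ is of finite type over a finite union of affine Deligne–Lusztig varieties, and such unions are schemes locally of finite type [HV, Theorem 1.2]. Compactly supported cohomology means the colimit over quasi-compact open subsets.

**Lemma 4.2.** *Let $J\subsetneq J'=u_\psi(k)J$ be pattern groups. Let $c$ be the number of signs for which $U_{F^{\pm1}\psi}\subset J$.*

- *If $c=2$, then $Y(J)$ is the preimage of $Y(J')$ in $G/J$, so it is an $\mathbb A^1$-bundle over $Y(J')$.*
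- *If $c=1$, then $Y(J)\to Y(J')$ is an isomorphism.*
- *If $c=0$, then $Y(J)\to Y(J')$ is a closed embedding, and $Y(J')\cong\{gJ:g^{-1}F(g)\in J\cdot FJ'\}$.*

*Proof.* Consider the conditions (A) $U_\psi\subset FJ$ and (B) $U_{F\psi}\subset J$. Since $F$ fixes no root, they are unchanged on replacing $J$ by $J'$.

If (A) holds, then $u_\psi(k)$ is absorbed into $FJ$. If (A) fails, then $J'\cap FJ'\subset J$. Similarly, if (B) holds, then $Fu_\psi(k)$ is absorbed into $J$. If (B) fails, then $J'\cap FJ'\subset FJ$. Hence, for $a,b\in J'$,
$$aF(b)\in J\cdot FJ\iff(a\in J\text{ or (A)})\text{ and }(b\in J\text{ or (B)}).$$

Let $gJ'\in Y(J')$, and write $g^{-1}F(g)=aF(b)$. For $u\in J'$, the point $guJ$ lies in $Y(J)$ exactly when

- $uJ=aJ$ if (A) fails, and
- $uJ=b^{-1}J$ if (B) fails.

Whenever one of these conditions is imposed, the coset in it is well defined and depends algebraically on $g$. So $Y(J)$ is the whole $\mathbb A^1$-bundle, one section of it, or the intersection of two sections. When $c=0$, the first section gives the last assertion. ∎

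We want the homology to be defined independently of $\theta$, but we will compute it using walls that depend on $\theta$. A two-parameter family accommodates both. For $\sigma=(t,s)$ with $t>0$ and $0\le s\le1$, put
$$\psi(\sigma)=\alpha(o+t\xi)+n-sd_\alpha/2 .$$
By Lemma 2.2, $T_0$ and the $U_\psi$ with $\psi(\sigma)>0$ generate a pattern group $J_\sigma$. We use only parameters at which no $\psi$ vanishes.

Write $\sigma<\sigma'$ if $(t'-t)|\alpha(\xi)|>|s'-s|d_\alpha/2$ for all $\alpha$. This order is directed, and both lines $s=0$ and $s=1$ are cofinal. For $\sigma\le\sigma'$, put
$$J_{\sigma,\sigma'}=J_\sigma\cap J_{\sigma'}=(U\cap J_\sigma)\,T_0\,(U^-\cap J_{\sigma'}),\qquad Y_{\sigma,\sigma'}=Y(J_{\sigma,\sigma'}),$$
$$D(\sigma)=\#\{\psi=(\alpha,n):\alpha\text{ a trough},\ \alpha(o)+n\ge0,\ \psi(\sigma)<0\}.$$

**Proposition 4.3.** *For $\sigma_1\le\sigma_2\le\sigma_3\le\sigma_4$, the square*
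$$\begin{array}{ccc}Y_{\sigma_1,\sigma_4}&\to&Y_{\sigma_2,\sigma_4}\\ \downarrow&&\downarrow\\ Y_{\sigma_1,\sigma_3}&\to&Y_{\sigma_2,\sigma_3}\end{array}$$
*is Cartesian. The horizontal maps are closed embeddings. The vertical maps are iterated $\mathbb A^1$-bundles of relative dimension $D(\sigma_4)-D(\sigma_3)$.*

*Proof.* By irrationality, the lines $\psi=0$ in $t>0$ with gradients of one sign are distinct. So we can move either parameter across them one at a time. Only positive gradients matter for the first parameter, and only negative gradients for the second.

At such a crossing, $\psi$ vanishes at the moving parameter and is positive at the fixed one. Moreover,
$$(F^{\mp1}\psi)(t,s)=\psi(t,s)+t\,\big(\alpha(F^{\pm1}\xi)-\alpha(\xi)\big).$$
So the number $c$ of Lemma 4.2 is given by (5). A crossing by the first parameter is a closed embedding at a peak and an isomorphism otherwise. A crossing by the second is an $\mathbb A^1$-bundle at a trough and an isomorphism otherwise.

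Finally, the map to the fiber product is a closed embedding between iterated $\mathbb A^1$-bundles of equal dimension over the same base. It is therefore an isomorphism. ∎

Given $m\geq1$ and $\sigma$, take $\sigma'$ large. By Lemma 2.1, replacing $T_0$ by $T_m$ gives a normal subgroup $J^m$ of $J=J_{\sigma,\sigma'}$. Put $Y^m_{\sigma,\sigma'}=Y(J^m)$.

If $g^{-1}F(g)\in J^m\tau FJ^m$ with $\tau\in T_0/T_m$, then the fiber of $Y^m_{\sigma,\sigma'}\to Y_{\sigma,\sigma'}$ over $gJ$ is
$$\{t\in T_0/T_m:t^{-1}\tau F(t)=1\}.\tag{6}$$
So this map is a $(T_0/T_m)^F$-torsor. These torsors are compatible with the maps of Proposition 4.3, which therefore also holds for the $Y^m$.

Write $a$ for $(a,0)$, and put $U_a=U\cap J_a$. The set $U_a\cdot FU_a$ is closed, being an orbit of an open subgroup of $U\times FU$ on the closed set $U\cdot FU$. By completeness, $X_a:=\varprojlim_{m,b}Y^m_{a,b}$ has point set $Y(U_a)$. The maps $X_a\to X_{a'}$ are closed embeddings, and $U=\bigcup U_a$. Hence $X=\bigcup_aX_a$ is an ind-scheme.

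**Definition 4.4.** Put
$$H_i(X)=\varinjlim_m\ \varprojlim_a\ H_c^{2D(b)-i}(Y^m_{a,b},\overline{\mathbb Q}_\ell)\qquad(b\gg0).$$
Trace maps identify the terms for different large $b$. The limit over $a$ is taken along restriction, and the colimit over $m$ along pullback. Let $H_i(X)[\theta]$ be the largest quotient on which $T(K)$ acts by $\theta$.

The groups $H_i(X)$ do not involve $\theta$, and A(1) is proved.

For small $a$, the scheme $X_a$ is the union of the translates of the parahoric Deligne–Lusztig scheme, and $Y^m_{a,b}$ is smooth of dimension $D(b)$. So when $X$ equals this $X_a$, as in the Coxeter case, we recover the usual homology.

## 5. Contracting $X$ across the walls

From now on $\theta$ is nonsingular, so no wall is singular.

Let $\mathcal L_\theta$ be the rank one local system on $T_0$ whose trace functions are $\chi$. For a pattern group $J$ contained in some $J_x$, pull $\mathcal L_\theta$ back along the projection to the torus factor (cf. [LNY2]). All such sheaves live on finite-dimensional quotients.

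The resulting sheaf $\mathcal L$ has as trace functions the *characters* $\chi$ of §2. By Chebotarev's theorem it is multiplicative, trivial on root groups, and compatible with restriction and with $F$.

For two such groups, $J\cap J'$ is connected. So $\mathcal L\boxtimes\mathcal L$ descends to a local system $\mathcal L$ on $J\cdot J'$, satisfying
$$\mathcal L(jyj')\cong\mathcal L(j)\otimes\mathcal L(y)\otimes\mathcal L(j').$$
On $J\cdot FJ$ it is invariant under $F$-twisted conjugation by $J$. It therefore defines a $G(K)$-equivariant local system $\mathcal L$ on $Y(J)$, compatible with the maps $Y(J)\to Y(J')$. By (6), this is the $\theta|_{T_0^F}$-part of the torsor $Y(J^m)$ whenever that torsor is defined and $m$ exceeds the depth of $\theta$.

**Proposition 5.1.** *For $\sigma_1\le\sigma_2\le\sigma_3$ on the line $s=1$, restriction is an isomorphism*
$$H_c^*(Y_{\sigma_2,\sigma_3},\mathcal L)\xrightarrow{\ \sim\ }H_c^*(Y_{\sigma_1,\sigma_3},\mathcal L).$$

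*Proof.* By Proposition 4.3, we may assume that $\sigma_3=\sigma_2$. We may also assume that the corresponding points $x,y\in\mathcal A$ are separated by a single wall $\psi=0$, where $\psi=(\alpha,n)$, $\psi(y)>0$, and $\alpha$ is a peak.

Let $z$ be the crossing point and put $J=J_z=J_x\cap J_y$. The inclusion $J\subset J_x$ has $c=2$. So $U_{\psi^*}\subset FJ$ and $FU_{\psi^*}\subset J$, and $Y(J)$ is a union of fibers of $\rho:G/J\to G/J_x$.

The inclusion $J\subset J_y$ has $c=0$. Since $J\cdot FJ_y=J_x\cdot FJ_y$, Lemma 4.2 gives
$$Y(J_y)\cong\{gJ:g^{-1}F(g)\in J_x\cdot FJ_y\}.$$
Let $Z$ be the complement of $Y(J)$ in this scheme. By proper base change, it suffices to show that $\mathcal L$ has no compactly supported cohomology on any fiber of $\rho|_Z$.

Let $gJ\in Z$. Write $g^{-1}F(g)=jF(u_\psi(a)h)$ with $j\in J$, $h\in J_z^+$ and $a\ne0$. The fiber of $\rho$ through $gJ$ consists of the points $guJ$ with $u=u_{\psi^*}(b)$ and $b\in k$. We have
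$$(gu)^{-1}F(gu)=(u^{-1}j)\cdot F(u_\psi(a)u)\cdot F(u^{-1}hu).\tag{7}$$
Here $u^{-1}j\in J_x$, and $u^{-1}hu\in J_z^+$ by Lemma 2.3. By multiplicativity, the outer two factors contribute constant sheaves in $b$.

Put $\eta=1+[ab]\varpi^{d_\alpha}$. If $\eta$ is a unit, then (2) gives $u_\psi(a)u\in U_{\psi^*}\alpha^\vee(\eta)U_\psi$. Since $FU_{\psi^*}\subset J$, the point $guJ$ lies in $Z$. The sheaf there is $\mathcal L_\theta(\alpha^\vee(\eta))$.

*Case $d_\alpha>0$.* The fiber is $\mathbb A^1$, and the sheaf is a nontrivial Artin–Schreier sheaf in $b$. Its cohomology vanishes.

*Case $d_\alpha=0$.* At $ab=-1$, use the representative $u=u_{-\alpha}(-[a]^{-1}\varpi^{-n})$. By (3), the element (7) then lies in $J_xF(w_\alpha([a]\varpi^n))FJ_y$. This set is disjoint from $J_xFJ_y$ by the affine Bruhat decomposition. So the fiber is $\{b:1+ab\ne0\}\cong\mathbb G_m$. The sheaf is the Kummer sheaf of $\chi_\alpha\neq1$, and its cohomology vanishes. ∎

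Now fix $x=o+\varepsilon\xi$ with $\varepsilon>0$ small, and put $D_0=D(\varepsilon,1)$. Let $\mathcal J$ be the group generated by $T_0$ and the root elements of $o$-level $\ge0$. It is a connected $F$-stable subgroup of the parahoric at $o$, and it contains $J_x$.

Put $\Gamma=\mathcal J^F$ and $Y^0=Y(J_x)\cap(\mathcal J/J_x)$. By Lang's theorem, $Y(J_x)=G(K)\times^\Gamma Y^0$. The variety $Y^0$ is smooth of dimension $\delta:=\delta(x,Fx)$.

By cofinality, the limit in Definition 4.4 can be computed along $s=1$. Also $T(K)=\Lambda\times T_0^F$, where $\Lambda=X_*(T)^F(\varpi)$ is central. Propositions 4.3 and 5.1 therefore give
$$H_i(X)[\theta]\cong\text{c-Ind}_{\Lambda\Gamma}^{G(K)}\big(\theta|_\Lambda\otimes R^{2D_0-i}\big),\qquad R^j:=H_c^j(Y^0,\mathcal L).\tag{8}$$

## 6. Purity

**Proposition 6.1.** *The map $H_c^*(Y^0,\mathcal L)\to H^*(Y^0,\mathcal L)$ is an isomorphism. Consequently $R^j$ is pure of weight $j$.*

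The second statement follows from the first by Deligne's weight bounds [De]. For the first we use the following criterion.

**Lemma 6.2.** *Let $\mathcal G$ be a constructible complex on $S\times\mathbb A^m$, and let $\mu:\mathbb A^m\times S\to S$ be smooth and surjective. Suppose that*
$$\mathcal G(\mu(b,g),a)\cong\mathcal G(g,a)\otimes\mathrm{AS}\big(\textstyle\sum c_ia_ib_i\big),$$
*where $\mathrm{AS}$ is a nontrivial Artin–Schreier sheaf and all $c_i\ne0$. Then $\mathrm{pr}_!\mathcal G\to\mathrm{pr}_*\mathcal G$ is an isomorphism on $S$.*

*Proof.* By smooth base change, the pullback of this map along $\mu$ is the map from the $!$-version to the $*$-version of the Fourier–Deligne transform of $\mathcal G$. That map is an isomorphism [La, Théorème 1.3.1.1]. ∎

*Proof of Proposition 6.1.* We work modulo a small normal $F$-stable congruence subgroup of $\mathcal J$. Call a local system on a locally closed subset *clean* if its $!$- and $*$-extensions agree.

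**Step 1: $\mathcal L$ on $J_xJ_{Fx}\subset\mathcal J$ is clean.** We use induction along a minimal gallery from $x$ to $Fx$, starting with the closed subset $J_x$. Let $y,z$ be consecutive points of the gallery, and let $\psi=(\alpha,n)$ satisfy $\psi(y)<0<\psi(z)$.

Since $\psi(x)<0$, we have $J_xJ_y=J_x(J_y\cap J_z)$ and $J_x\cap J_z\subset J_y$. So $(g,a)\mapsto gu_\psi(a)^{-1}$ is an isomorphism $J_xJ_y\times\mathbb A^1\to J_xJ_z$.

Let $\Delta_y$ be the clean extension of $\mathcal L$ from $J_xJ_y$, and put $\mathcal G(g,a)=\Delta_y(gu_\psi(a))$. The two extensions from $J_xJ_z$ are $\mathrm{pr}_!\mathcal G$ and $\mathrm{pr}_*\mathcal G$.

If $d_\alpha>0$, Lemma 2.3 gives $\mathcal G(gu_{\psi^*}(b),a)\cong\mathcal G(g,a)\otimes\mathrm{AS}(cab)$ with $c\neq0$. Lemma 6.2 applies.

If $d_\alpha=0$, compactify $\mathbb A^1$ to $\mathbb P^1$ and put $b=1/a$. By (3),
$$\mathcal G(g,a)\cong\Delta_y\big(gu_{\psi^*}(b)w_\alpha(\varpi^n)\big)\otimes\mathcal L_\theta(\alpha^\vee([b])).$$
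After a change of the variable $g$ that is regular at $b=0$, this is the external product of $\Delta_y$ with a nontrivial Kummer sheaf. Its $!$- and $*$-extensions across $b=0$ agree, so again $\mathrm{pr}_!\mathcal G=\mathrm{pr}_*\mathcal G$.

Write $\Delta=\Delta_{Fx}$. The Lang map is étale, so $\mathcal L$ on $Y^0\subset\mathcal J/J_x$ is also clean. Let $\mathcal K$ be its extension.

**Step 2: the affine directions.** Let $\Phi_0=\{\alpha:d_\alpha=0,\ \alpha(o)\in\mathbb Z\}$. This set is stable under its own reflections, so it is a root system. Levels are now taken at $o$.

Let $\mathcal B$ be generated by $T_0$ and the root elements of level $\geq0$, omitting those of level $0$ for negative roots in $\Phi_0$. It is a pattern group. Indeed, by Lemma 2.2, a commutator factor of level $0$ with root in $\Phi_0$ can only come from two elements of level $0$ with roots in $\Phi_0$.

Let $\psi_1,\dots,\psi_m$ be the affine roots that vanish at $o$ and have $\alpha<0$ and $d_\alpha>0$. Put $u(a)=\prod u_{\psi_i}(a_i)$ and $u^*(b)=\prod u_{\psi_i^*}(b_i)$. Then $u$ identifies $\mathbb A^m$ with $\mathcal B/J_x$.

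By Lemma 2.3, the element $u(a)^{-1}u^*(b)u(a)$ lies in $J_x$, and $\mathcal L$ pulls back along it to $\mathrm{AS}(\sum c_ia_ib_i)$ with all $c_i\ne0$. So Lemma 6.2 applies to
$$\mathcal G(y,a)=\Delta\big(u(a)^{-1}yF(u(a))\big),\qquad\mu(b,y)=u^*(b)y .$$
Pulling back along the Lang map and descending along $\mathcal J\to\mathcal J/\mathcal B$, we get $\pi_!\mathcal K=\pi_*\mathcal K$ for $\pi:\mathcal J/J_x\to\mathcal J/\mathcal B$.

**Step 3: $\mathcal J/\mathcal B$ is proper.** Let $\alpha$ be simple in $\Phi_0$. The root elements of level $\ge0$ for $\pm\alpha$ generate a homomorphic image $S_\alpha$ of $\mathrm{SL}_2(\mathcal O)$. Let $\mathcal B^\alpha$ be generated by $J_o^+$ and the level $0$ root elements of $\mathcal B$ with root other than $\alpha$.

By Lemmas 2.2 and 2.3, $S_\alpha$ normalizes $\mathcal B^\alpha$. Here we use that a root $\pm i\alpha+j\beta\in\Phi_0$ with $j\geq 1$ and $\beta\in\Phi_0^+\setminus\{\alpha\}$ again lies in $\Phi_0^+\setminus\{\alpha\}$.

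Thus $\mathcal P_\alpha=S_\alpha T_0\mathcal B^\alpha$ is a group containing $\mathcal B$, and $\mathcal P_\alpha/\mathcal B$ is an image of $\mathbb P^1$. The connected groups $\mathcal B$ and $\mathcal P_\alpha$ generate $\mathcal J$. So $\mathcal J/\mathcal B$ is the image of a proper variety $\mathcal P_{\alpha_1}\times^{\mathcal B}\cdots\times^{\mathcal B}\mathcal P_{\alpha_N}/\mathcal B$.

The three steps together give $H_c^*(Y^0,\mathcal L)=H^*(Y^0,\mathcal L)$. ∎

## 7. Proof of Theorem A

Take a second nonsingular pair $(T',\theta')$, with its own admissible vector, and mark its objects with primes. Enlarge $E$ so that it splits both tori.

Put $\bar R'^j=H_c^j(Y'^0,\mathcal L'^{-1})$. It is pure of weight $j$, by Proposition 6.1 for $\theta'^{-1}$. Let $\gamma\in\Gamma'$ and let $[E:K]$ divide $\nu$. By the Lefschetz formula, the traces of $\gamma F^\nu$ on the alternating sums of the $R'^j$ and of the $\bar R'^j$ are complex conjugate. Purity separates the degrees, so $\bar R'^j$ is dual to $R'^j$ as a representation of $\Gamma'$.

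Let $\Omega=\mathcal Jg\mathcal J'$ with $g\in G(K)$. Replace $\Omega$ by its quotient by a small congruence subgroup of $\mathcal J'$. Replace $\mathcal J$ and $\mathcal J'$ by finite-dimensional quotients that act on it. Put
$$M^{ij}=\big(R^i\otimes\bar R'^j\otimes\mathbb C[\Omega^F]\big)^{\Gamma\times\Gamma'}\cong\bigoplus_{h\in\Gamma\backslash\Omega^F/\Gamma'}\mathrm{Hom}_{\Gamma\cap{}^h\Gamma'}({}^hR'^j,R^i).$$
Let $N_\Omega$ be the number of cosets $T_0^Fw$ in $G(K)\cap\mathcal Jg\mathcal J'$ such that $w$ conjugates $(T',\theta'|_{T_0'^F})$ to $(T,\theta|_{T_0^F})$.

**Proposition 7.1.** *If $[E:K]$ divides $\nu$ and $Q=q^\nu$, then*
$$\sum_{i,j}(-1)^{i+j}\mathrm{tr}(F^\nu\mid M^{ij})=Q^{(\delta+\delta')/2}N_\Omega .$$

*Proof.* Consider
$$\Sigma=\{(y,y',z)\in J_xJ_{Fx}\times J'_{x'}J'_{Fx'}\times\Omega:\ yF(z)y'^{-1}=z\}.$$
Let $\tilde Y\subset\mathcal J$ and $\tilde Y'\subset\mathcal J'$ be the preimages of $Y^0$ and $Y'^0$. By Lang's theorem, the map
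$$(h,h',\omega)\mapsto(h^{-1}F(h),\,h'^{-1}F(h'),\,h^{-1}\omega h')$$
identifies $\Sigma$ with $(\Gamma\times\Gamma')\backslash(\tilde Y\times\tilde Y'\times\Omega^F)$.

The variety $\tilde Y\times\tilde Y'$ is a torsor over $Y^0\times Y'^0$ under the connected group $J_x\times J'_{x'}$. So, by the Lefschetz formula, the left side of the proposition equals
$$|(J_x\times J'_{x'})(\mathbb F_Q)|^{-1}\sum_{\Sigma(\mathbb F_Q)}\chi(y)\chi'(y')^{-1}.\tag{9}$$

Let $E'/K$ be unramified of degree $\nu$. Apply §3 over $E'$ to $\chi^{-1}$ and $\chi'^{-1}$, so that $e_x$ is the normalized measure $\chi(j)\,dj$. Since $|J_xJ_{Fx}(\mathbb F_Q)|=Q^\delta|J_x(\mathbb F_Q)|$, the sum (9) is $Q^{\delta+\delta'}$ times the trace of
$$A:\phi\mapsto e_xe_{Fx}\,F(\phi)\,e'_{Fx'}e'_{x'}$$
on functions on $\Omega(\mathbb F_Q)$. The image of $A$ lies in $e_x\mathcal He'_{x'}$.

Let $\mathcal N\subset G(E')$ be the set of elements conjugating $(T',\chi')$ to $(T,\chi)$. If $\mathcal N$ is empty, then $e_x\mathcal He'_{x'}=0$ by Theorem B(1), and both sides vanish. Otherwise, by (4), this space has the basis $b_w=e_xwe'_{x'}$, indexed by $T(\mathcal O_{E'})\backslash\mathcal N$.

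No wall is singular, so Lemma 3.1(d) gives
$$Ab_w=e_x\,e_{Fx}\,e_{F(wx')}\,e_{F(w)x'}\,F(w)=Q^{-(\delta+\delta'+\delta(x,wx')-\delta(x,F(w)x'))/2}\,b_{F(w)} .$$
Only $F$-stable cosets contribute to the trace. By Lang's theorem for $T_0$, each has a representative in $G(K)$, and so contributes $Q^{-(\delta+\delta')/2}$. The norm $T(\mathcal O_{E'})\to T_0^F$ is surjective, so exactly $N_\Omega$ such cosets lie in the double coset. ∎

The space $M^{ij}$ is pure of weight $i+j$, so there is no cancellation in Proposition 7.1. Hence
$$M^{ij}=0\ \text{ unless } i+j=\delta+\delta',\qquad\sum_{i,j}\dim M^{ij}=N_\Omega .\tag{10}$$

**Proof of A(2).** Take the two sets of data equal, and take $\Omega=\mathcal J$. Then $M^{ii}=\mathrm{End}_\Gamma(R^i)$ and $N_\Omega\ge1$. By (10), $R^i\ne0$ exactly for $i=\delta$. By (8), the unique nonzero homological degree is $2D_0-\delta$. It remains to compute this number.

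The values $\alpha(\xi)$ sum to zero along each $F$-orbit of roots. By (5), each maximal run of positive roots in an orbit contains exactly one peak, and each negative run contains exactly one trough. So an $F$-invariant function on $\Phi$ has the same sum over the peaks, over the troughs, and over $\Phi^+\cap F\Phi^-$.

In particular, $\delta$ is the number of $\psi$ with $\psi(o)=0$ whose gradient is a trough. Hence $2D_0-\delta=\sum_{\text{troughs}}\kappa(\alpha)$, where
$$\kappa(\alpha)=\#\big((\alpha(o)+\mathbb Z)\cap[0,d_\alpha/2]\big)+\#\big((\alpha(o)+\mathbb Z)\cap[0,d_\alpha/2)\big).$$
The function $\kappa$ is $F$-invariant, and $\kappa(\alpha)+\kappa(-\alpha)=2(d_\alpha+\epsilon_\alpha)$. Averaging its sums over the peaks and over the troughs gives $2D_0-\delta=r_\theta$.

**Proof of A(3).** If $\theta|_\Lambda\ne\theta'|_\Lambda$, both sides of the formula vanish. Otherwise apply Mackey's formula to (8), and sum (10) over the double cosets $\Omega$ modulo $\Lambda$. This gives the stated dimension.

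Now take the two sets of data equal. The group $N_G(T)(K)$ fixes $o$. So, by (10), only elements of the stabilizer $G(K)_o$ intertwine $R^\delta$.

The group $G(K)_o/\Lambda$ is compact. The representation of $G(K)_o$ induced from $\theta|_\Lambda\otimes R^\delta$ is therefore a finite sum of irreducible representations, each intertwined only by $G(K)_o$. Each of them compactly induces to an irreducible supercuspidal representation, by the standard criterion [BH, §11.4].

**Proof of A(4).** Suppose some $\chi_\alpha$ is trivial. The reflections in such roots generate an $F$-stable group $W'$ that fixes $\chi$. The map $w\mapsto w^{-1}F(w)$ on $W'$ takes values of sign $+1$, so it is not bijective. Hence $W'^F\neq1$.

An element of $W'^F$ fixes $\theta|_{T_0^F}$, by surjectivity of the norm, and it fixes $\Lambda$ pointwise. So it fixes $\theta$. Thus a character with trivial stabilizer in $W^F$ is nonsingular, and A(3) shows that $\pi(T,\theta)$ is irreducible. ∎
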